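\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tam}{Tam}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
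\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Eb}{\overline{E}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\Frob}{\mathrm{Frob}}

\title{Adjoint Selmer groups and adjoint $L$-values at Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $\lambda$-part of the Tamagawa number conjecture for the adjoint motive of a newform of weight $k\geq 2$ and level $N$ at every prime $\lambda\nmid Nk!$ where the residual Galois representation is reducible. These primes are excluded in the theorem of Diamond, Flach and Guo. The main step, which we carry out for Hilbert modular forms over abelian fields, equates the length of an adjoint Selmer group with that of a congruence module. It does not require the Hecke algebra to be Gorenstein.
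\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Tamagawa number conjecture of Bloch and Kato \cite{BK} extends the class number formula to arbitrary motives. One of its best understood non-abelian cases is the adjoint motive of a modular form $f$. Hida \cite{Hida} discovered that $L(1,\Ad f)$, divided by a period, measures the congruences between $f$ and other cusp forms. Wiles and Taylor--Wiles \cite{Wiles}, \cite{TW} showed that the same congruences give the order of a Selmer group. In their exact form, both statements rest on the irreducibility of the residual Galois representation. This fails in the very first examples: the newform of weight $2$ and level $11$ is congruent to an Eisenstein series modulo $5$, and so is the newform of weight $12$ and level $1$ modulo $691$. A prime at which the residual representation is reducible is called an Eisenstein prime. Such primes are the subject of this article.\\

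We first recall what is known at the other primes. Let $f$ be a newform of weight $k\geq2$, level $N$ and arbitrary character, with coefficients in a number field $K$. Let $A_f$ be its trace zero adjoint motive, so that $L(A_f,s)=L(s,\Ad f)$. Let $\lambda$ be a prime of $K$ above $p$.

\begin{thm}[Diamond--Flach--Guo \cite{DFG}]\label{thm:DFG}
Assume that $\lambda\nmid Nk!$ and that the residual representation of $f$ at $\lambda$ is absolutely irreducible over the quadratic subfield of $\Q(\mu_p)$. Then the $\lambda$-part of the Tamagawa number conjecture holds for $A_f$ and $A_f(1)$.
\end{thm}

For an irreducible residual representation, the second hypothesis can fail only if $p=2k-1$ or $p=2k-3$. The main restriction is therefore that $\lambda$ is not Eisenstein. The proof of Theorem \ref{thm:DFG} shows that the Hecke algebra is a complete intersection, whereas Eisenstein Hecke algebras need not even be Gorenstein \cite{WWE21}. Moreover, at an Eisenstein prime the Selmer group depends on the choice of a lattice.\\

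Our first result says that Wiles's equality nevertheless holds for one particular lattice. Let $F$ be a totally real abelian field in which $p$ is unramified. Let $f$ now be a Hilbert newform over $F$ of parallel weight $k$, with $2\leq k<p$, and of level prime to $p$. Let $V_f$ be its Galois representation, in the cohomological normalization, over a $p$-adic field $E$ with ring of integers $\OO$. Assume that
\begin{enumerate}
\item[(i)] the semisimplified reduction of $V_f$ is $\chi_1\oplus\chi_2$, with $\chi_1$ unramified above $p$,
\item[(ii)] the character $\chi_2/\chi_1$ extends to $\mathrm{Gal}(\overline\Q/\Q)$.
\end{enumerate}
When $F=\Q$, these conditions say only that the reduction is reducible. Let $\cM_f\subset V_f$ be the lattice whose reduction is a non-split extension with quotient $\chi_1$, and put $W_f=\ad^0\cM_f\otimes E/\OO$. Let $\Sigma$ be a non-empty finite set of primes of $F$ not above $p$, containing those which divide the level. The Selmer group $H^1_\Sigma(F,W_f)$ and the cuspidal congruence ideal $\eta_f^\Sigma$ are defined in Section \ref{sec:selmer}.

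\begin{thm}[Theorem \ref{main1}]\label{intro1}
Under the conditions {\rm (i)} and {\rm (ii)}, we have
$$
\len_{\OO}H^1_\Sigma(F,W_f)=\len_{\OO}\OO/\eta_f^\Sigma .
$$
\end{thm}

The proof occupies Sections \ref{sec:duality} and \ref{sec:def}. For $F=\Q$ we then show that $\cM_f$ is the lattice given by the compactly supported cohomology of a modular curve. It follows that $\eta_f^\Sigma$ is generated by the imprimitive value $L^\Sigma(1,\Ad f)$ divided by the period of $\cM_f$ (Theorem \ref{main2}). This leads to our main result.

\begin{thm}[Theorem \ref{main3}]\label{intro2}
Let $f$ be an elliptic newform of weight $k\geq2$, level $N$ and arbitrary character. Let $\lambda\nmid Nk!$ be an Eisenstein prime of $f$. Then the $\lambda$-part of the Tamagawa number conjecture holds for $A_f$ and $A_f(1)$.
\end{thm}

Together with Theorem \ref{thm:DFG}, it gives a statement with no hypothesis on the Galois representation.

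\begin{cor}\label{cor}
For every elliptic newform $f$ of weight $k\geq 2$ and level $N$, the Tamagawa number conjecture for $A_f$ and $A_f(1)$ holds at all $\lambda\nmid N\,k!\,(2k-1)(2k-3)$. In particular it holds for the symmetric square of any elliptic curve over $\Q$, at $s=1$ and $s=2$, at every prime $p\geq5$ of good reduction.
\end{cor}

Both are proved in Section \ref{sec:TNC}. We do not treat the primes dividing $Nk!$, nor the irreducible dihedral cases with $p=2k-1$ or $2k-3$.\\

Earlier exact results at Eisenstein primes come from theorems identifying a deformation ring with a complete intersection Hecke algebra. Such theorems were proved by Skinner--Wiles \cite{SW97}, Calegari--Emerton \cite{CE}, Berger--Klosin \cite{BeK} and Wake--Wang-Erickson \cite{WWE18}, \cite{WWE21}, under restrictions on the level or cyclicity assumptions on Galois cohomology. We make no such assumption. Without residual hypotheses, Newton and Thorne \cite{NT} proved that adjoint Selmer groups are finite; for effective bounds, see the recent work of Khare and Patrikis \cite{KP}. The long version of \cite{DFG} already suggests that the work of Skinner and Wiles should allow one to shrink the set of excluded primes.\\

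We use no patching argument of our own. Instead we take as input the finiteness and modularity theorem of Skinner--Wiles \cite{SW99}, in the form given by Pan \cite{Pan}, and the theorem of \cite{NT}. These results say nothing about lengths. Our contribution is to deduce an exact formula from them, by Grothendieck duality on the projective scheme of representations whose reduction is non-split with quotient $\chi_1$. This scheme can have vertical components of large dimension, but its derived ring of functions is the cuspidal Hecke algebra. The graded rings and projective moduli spaces that we use go back to Bella\"iche--Chenevier \cite{BC} and Wang-Erickson \cite{WE}. The local Jacobian computation is Tate's \cite[Appendix]{MR}. Proposition \ref{generation} is an analogue of a theorem of Vatsal \cite{Va} on multiplicative subgroups of $J_0(N)$, with a different proof.

\section{Notation and conventions}

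\subsection{Galois representations}\label{sec:galois}
Let $E$ be a finite extension of $\Q_p$, with ring of integers $\OO$, maximal ideal $\lambda$ and residue field $\F$. We are free to enlarge $E$. We write $\cyc$ for the cyclotomic character, and Frobenius elements are geometric.

Let $F$, $k$, $f$ and $\Sigma$ be as in Theorem \ref{intro1}, and put $r=[F:\Q]$. Note that $p$ is odd. Let $G$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$, $p$ and $\infty$. We write $G_v$ and $I_v$ for the local Galois group and the inertia group at $v$.

For a newform $g$ of parallel weight $k$, the representation $V_g$ is normalized so that the traces of Frobenius are the Hecke eigenvalues. It is irreducible and compatible with the local Langlands correspondence. If the level is prime to $p$, it is crystalline above $p$, and the Hodge filtration has jumps $0$ and $k-1$. We put $\delta=\det V_f$. This is $\cyc^{1-k}$ times a character of finite order.

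For $v\mid p$, a finite $\OO[G_v]$-module is called \emph{Fontaine--Laffaille} if it is a subquotient of a crystalline representation with jumps in $[0,p-2]$. We extend this notion to profinite modules by passing to the limit. We write $\mathbb{D}$ for the exact covariant equivalence with Fontaine--Laffaille modules, and recall that their morphisms are strict for the filtration. When $F=\Q$, this theory shows that (i) holds as soon as the reduction of $V_f$ is reducible.

Since $1\leq k-1\leq p-2$, the character $\chi_2$ is ramified at each $v\mid p$. We fix an element $\sigma$ of an inertia group above $p$, of pro-order prime to $p$, such that $\chi_2(\sigma)\neq1$.

\begin{defn}
Let $S$ be a complete Noetherian local $\OO$-algebra. A continuous representation $\rho=(\rho_{ij}):G\to\mathrm{GL}_2(S)$ is \emph{adapted} if it is Fontaine--Laffaille above $p$ and
$$
\det\rho=\delta,\qquad \rho(\sigma)=\diag(1,\delta(\sigma)),\qquad \tr\rho\equiv\chi_1+\chi_2 \pmod{\m_S}.
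$$
\end{defn}

For an adapted representation and $\gamma,\gamma'\in G$, we have
\begin{equation}\label{entries}
\begin{split}
\rho_{11}(\gamma)&=\frac{\tr\rho(\sigma\gamma)-\delta(\sigma)\tr\rho(\gamma)}{1-\delta(\sigma)},\\
\rho_{12}(\gamma)\rho_{21}(\gamma')&=\rho_{11}(\gamma\gamma')-\rho_{11}(\gamma)\rho_{11}(\gamma').
\end{split}
\end{equation}
Thus $\rho_{11}$ and $\rho_{22}$ reduce to $\chi_1$ and $\chi_2$, and $\rho_{12}(\gamma)\rho_{21}(\gamma')\in\m_S$.

\subsection{The Selmer group and the congruence ideal}\label{sec:selmer}
Every stable lattice in $V_f$ has a basis in which the representation is adapted. The lattice is generated over $\OO[G]$ by its $\sigma$-fixed vectors if and only if some $\rho_{21}(\gamma)$ is a unit. This happens if and only if its reduction is non-split with quotient $\chi_1$. As $V_f^\sigma$ is a line, there is exactly one such lattice $\cM_f$ up to homothety (compare \cite{Ribet}).

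For $v\mid p$, let $H^1_f(F_v,W_f)$ be the image of the Bloch--Kato subspace $H^1_f(F_v,\ad^0V_f)$. We define
$$
H^1_\Sigma(F,W_f)=\ker\Big(H^1(G,W_f)\to\bigoplus_{v\mid p}H^1(F_v,W_f)/H^1_f(F_v,W_f)\Big).
$$
The group $H^1_f(F_v,W_f)$ is also the direct limit of the groups of Fontaine--Laffaille classes in $H^1(F_v,W_f[\lambda^n])$; see \cite[\S2.1]{DFG}.

Let $\mathcal N$ be the set of newforms $g$ of parallel weight $k$ and level supported in $\Sigma$ such that $V_g$ has determinant $\delta$ and semisimplified reduction $\chi_1\oplus\chi_2$. It is finite, because the reduction determines the Swan conductors. Let $T\subset\prod_{g\in\mathcal N}\Eb$ be the $\OO$-algebra generated by the Hecke eigenvalues outside $\Sigma$ and $p$. Let $\theta_f:T\to\OO$ be the projection to the factor $f$. We put
$$
\eta_f^\Sigma=\theta_f(\Ann_T\ker\theta_f).
$$

\section{Duality for a class of graded rings}\label{sec:duality}

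This section is pure commutative algebra. Fix integers $d\geq0$, $a\geq r\geq1$ and $b\geq1$. In
$$
P=\OO[[t_1,\dots,t_d,x_1,\dots,x_a,y_1,\dots,y_b]]
$$
we give the $t_i$ weight $0$, the $x_i$ weight $1$ and the $y_j$ weight $-1$. Let $P_n$ be the set of series all of whose monomials have weight $n$, and let $\bP=\bigoplus_{n\in\Z}P_n$. Let $\bR=\bigoplus_n R_n$ be the quotient of $\bP$ by
\begin{equation}\label{count}
d+r-1\text{ elements of }P_0,\qquad a-r\text{ elements of }P_1,\qquad b\text{ elements of }P_{-1}.
\end{equation}
We do not assume that these form a regular sequence. Put
$$
R^c=R_0/\Ann(R_{-r}),\qquad X=\Proj\bigoplus_{n\geq0}R_{-n}.
$$

\begin{pro}\label{duality}
Assume that $R_0$ is finite over $\OO$.
\begin{enumerate}
\item[\rm(1)] The ring $R^c$ is free over $\OO$, and $R_{-r}\simeq\Hom_\OO(R^c,\OO)$ as $R_0$-modules.
\item[\rm(2)] Let $\xi:\bR\to\OO$ be an $\OO$-algebra homomorphism with $\xi(R_{-1})=\OO$. Let $\p$ be the kernel of the induced map $R^c\to\OO$, and assume that $R^c$ is reduced. Let $\Phi$ be the conormal module of the section $\Spec\OO\to X$ given by $\xi$. Then
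$$
\len_\OO\Phi=\len_\OO\OO/\xi(\Ann_{R^c}\p).
$$
\end{enumerate}
\end{pro}

\begin{proof}
\emph{The ambient scheme.} Consider the quotient of $\Spec\OO[t,x,y]\smallsetminus\{y=0\}$ by $\mathbb G_m$. It is the product of $\mathbb A^d$ with the total space of $\OO(-1)^{\oplus a}$ over $\mathbb P^{b-1}$. Hence it is smooth over $\OO$ of relative dimension $m=d+a+b-1$. Its canonical bundle is $\omega=\cL^{a-b}$, where $\cL$ is the pull-back of $\OO(1)$. The functions $t_i$ and $s_{ij}=x_iy_j$ define a projective morphism from it to the affine space of dimension $n_0=d+ab$.

Let $Z$ be its base change to $\Lambda=\OO[[t_i,s_{ij}]]$. Then $Z$ is the quotient of $\Spec\bP\smallsetminus\{y=0\}$ by $\mathbb G_m$, and elements of $P_n$ are sections of $\cL^{-n}$. The relations \eqref{count} form a section of
$$
\mathcal E=\OO_Z^{\oplus(d+r-1)}\oplus(\cL^{-1})^{\oplus(a-r)}\oplus\cL^{\oplus b},
$$
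with zero scheme $X$. The rank of $\mathcal E$ is $m$, and $\omega\otimes\det\mathcal E=\cL^r$. Let $\cK$ be the Koszul complex of this section, placed in degrees $[-m,0]$. Then
\begin{equation}\label{selfdual}
R\mathcal Hom(\cK,\omega[m])\simeq\cK\otimes\cL^r .
\end{equation}
Put $C=R\Gamma(Z,\cK)$ and $C'=R\Gamma(Z,\cK\otimes\cL^r)$. The cohomology sheaves of $\cK$ are coherent on $X$, which is projective over $R_0$. So the cohomology of $C$ and of $C'$ is finite over $\OO$.

\emph{The complexes $C$ and $C'$ lie in degrees $\leq0$.} Let $\mathbf K$ be the graded Koszul complex of the relations over $\bP$. The local cohomology of $\bP$ along $(y)$ is concentrated in degree $b$; call it $Q$. It is generated over $\OO[[t]]$ by the monomials $x^\alpha y^{-\beta}$ with all $\beta_j\geq1$, so its weights are $\geq b$. For each $j$ there is an exact triangle
$$
(\mathbf K\otimes Q)_{-j}[-b]\to\mathbf K_{-j}\to R\Gamma(Z,\cK\otimes\cL^j)\to .
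$$
The basis vectors of $\mathbf K$ have weight $\geq-b$. Those of weight $-b$ involve all $b$ relations of weight $-1$, so they lie in degrees $\leq-b$. Thus the first term of the triangle vanishes for $j=r$, and lies in degrees $\leq0$ for $j=0$. We conclude that $C$ and $C'$ lie in degrees $\leq0$, that $H^0(C')=R_{-r}$, and that $R_0\to H^0(C)$ is surjective.

\emph{Proof of} (1). The relative dualizing complex of $Z$ over $\Lambda$ is $\omega[m-n_0]$. On complexes of $\Lambda$-modules with cohomology finite over $\OO$, local duality for $\Lambda$ and for $\OO$ identifies $R\Hom_\Lambda(-,\Lambda[n_0])$ with $R\Hom_\OO(-,\OO)$. Grothendieck duality and \eqref{selfdual} therefore give
$$
C'\simeq R\Hom_\OO(C,\OO).
$$
As $C'$ has no cohomology in positive degrees, $\mathrm{Ext}^1_\OO(H^{-i}(C),\OO)=0$ for $i\geq0$ and $\Hom_\OO(H^{-i}(C),\OO)=0$ for $i>0$. Hence $C$ is a free $\OO$-module placed in degree $0$, and $R_{-r}$ is its dual. The cyclic $R_0$-module $H^0(C)$ has the same annihilator as its dual, so $H^0(C)=R^c$.

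\emph{Proof of} (2). Let $i:\Spec\OO\to Z$ be the section. We trivialize $i^*\cL$ by means of $\xi$. The natural map $\cK\to i_*\OO$ induces $\xi:R^c\to\OO$ on $H^0$. The sheaf $i_*\OO$ is its own dual for the duality \eqref{selfdual}, so the dual map and the natural map form a sequence
\begin{equation}\label{gysin}
i_*\OO\to\cK\otimes\cL^r\to i_*\OO .
\end{equation}
The composite is multiplication by some $c\in\OO$. We compute $c$, up to a unit, in two ways.

The local ring of $Z$ at the closed point of the section is regular, and the section is cut out there by a regular sequence $u_1,\dots,u_m$. Write the $m$ local equations of $X$ as $\sum_\beta J_{\alpha\beta}u_\beta$. Then $i^*J$ is a presentation matrix of $\Phi$. The map from $\cK$ to the Koszul resolution of $i_*\OO$ is given by the exterior powers of $J$. Its dual is multiplication by $\det J$ in degree $0$. Thus $c=i^*\det J$, and $\len\Phi=\len\OO/c$.

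On global sections, \eqref{gysin} becomes $\OO\to\Hom_\OO(R^c,\OO)\to\OO$. The first map sends $1$ to $\xi|_{R^c}$. The second is $\xi|_{R_{-r}}$, which is surjective and kills $\p R_{-r}$. So it is evaluation at an element $z\in\Ann\p$ which is not divisible by $\lambda$. Since $R^c$ is reduced, $\Ann\p$ is free of rank one, and $z$ generates it. Hence $c=\xi(z)$ generates $\xi(\Ann\p)$.
\end{proof}

\section{Selmer groups and congruence ideals}\label{sec:def}

\subsection{The graded deformation ring}
Let $\rb=\diag(\chi_1,\chi_2)$. On complete Noetherian local $\OO$-algebras with residue field $\F$, the adapted lifts of $\rb$ are represented by a ring $R$. We denote the universal lift by $\rho$. Its entries generate $R$ topologically.

Conjugate $\rho$ modulo $\m_R^n$ by $\diag(u,1)$, where $u$ is an indeterminate. The entries of the result generate an Artinian local subring of $(R/\m_R^n)[u^{\pm1}]$ with residue field $\F$, and the result is an adapted lift over this subring. The universal property therefore gives compatible gradings on the rings $R/\m_R^n$. The entries $\rho_{11},\rho_{22}$ have weight $0$, the entries $\rho_{12}$ have weight $1$, and the entries $\rho_{21}$ have weight $-1$.

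Let $R_n\subset R$ be the part of weight $n$, and let $\bR=\bigoplus_nR_n$. By \eqref{entries}, the ring $R_0$ is topologically generated by the traces. The $R_0$-modules $R_1$ and $R_{-1}$ are generated by the $\rho_{12}(\gamma)$ and the $\rho_{21}(\gamma)$ respectively, and together they generate the $R_0$-algebra $\bR$.

\begin{pro}\label{presentation}
The ring $\bR$ has a presentation of the form \eqref{count}, with $r=[F:\Q]$.
\end{pro}

\begin{proof}
The Fontaine--Laffaille condition is formally smooth \cite[\S2.4.1]{CHT}. Let $L_v\subset H^1(F_v,\ad^0\rb)$ be its tangent space. The Selmer complex with these conditions above $p$, and no condition at $\Sigma$, has cohomology groups $\mathsf H^1,\mathsf H^2$ fitting in an exact sequence
\begin{multline*}
0\to\mathsf H^1\to H^1(G,\ad^0\rb)\to\bigoplus_{v\mid p}H^1(F_v,\ad^0\rb)/L_v\\
\to\mathsf H^2\to H^2(G,\ad^0\rb)\to\bigoplus_{v\mid p}H^2(F_v,\ad^0\rb)\to0 .
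\end{multline*}
The last map is surjective by Poitou--Tate duality, because $\Sigma\neq\emptyset$.

The tangent space of $R$ consists of the cocycles which vanish at $\sigma$ and whose class is in $\mathsf H^1$. It maps isomorphically to $\mathsf H^1$, because $\sigma$ has order prime to $p$ and $(\ad^0\rb)^\sigma=(\ad^0\rb)^G$. Homogeneous generators give a minimal presentation $R=P/J$, with $J$ homogeneous. The condition on $\rho(\sigma)$ can always be achieved by conjugation, so it causes no obstruction. The usual obstruction class \cite[\S2.2]{CHT} thus embeds the dual of $J/\m_PJ$ in $\mathsf H^2$. This class is canonical, hence invariant under the conjugation that defines the grading. So the embedding respects the decomposition
$$
\ad^0\rb=\F(\chi_1/\chi_2)\oplus\F\oplus\F(\chi_2/\chi_1),
$$
whose summands account for the generators and relations of weight $1$, $0$ and $-1$.

By \cite[\S2.4.1]{CHT}, the difference $\dim L_v-\dim H^0(F_v,-)$ equals $[F_v:\Q_p]$ on the first summand and $0$ on the other two. The characters $(\chi_1/\chi_2)^{\pm1}$ are totally odd. The global and local Euler characteristic formulas now show that $\dim\mathsf H^1-\dim\mathsf H^2$ equals $r$, $1-r$ and $0$ on the three summands. So if there are $a$, $d$, $b$ generators of weight $1$, $0$, $-1$, then there are at most $a-r$, $d+r-1$, $b$ relations of these weights. We add zero relations if necessary. If $b=0$, we also add a variable $y_1$ and the relation $y_1$.
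\end{proof}

\subsection{Finiteness and modularity after Skinner--Wiles and Pan}
We use three results from the literature. In the first, $\cyc$ has Hodge--Tate weight $-1$.

\begin{thm}[{\cite{SW99}, \cite[Theorem 5.1.2]{Pan}}]\label{pan}
Let $F$ be a totally real abelian field in which the odd prime $p$ is unramified. Let $\chi:G\to\OO^\times$ be totally odd and de Rham above $p$. Assume that $\overline\chi$ extends to $\mathrm{Gal}(\overline\Q/\Q)$ and is non-trivial on $G_v$ for each $v\mid p$. Let $R^{\mathrm{ps,ord}}$ classify the two-dimensional pseudorepresentations of $G$ which lift $1+\overline\chi$, have determinant $\chi$, and are a sum of characters $\psi_{v,1}+\psi_{v,2}$ on each $G_v$, $v\mid p$, with $\psi_{v,1}$ lifting $1$.
\begin{enumerate}
\item[\rm(1)] The ring $R^{\mathrm{ps,ord}}$ is finite over the Iwasawa algebra which parametrizes the characters $\psi_{v,1}|_{I_v}$.
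\item[\rm(2)] Let $V$ be an irreducible representation given by an $\Eb$-point of $R^{\mathrm{ps,ord}}$. Assume that each $V|_{G_v}$ has a de Rham subcharacter whose Hodge--Tate weights are strictly smaller than those of the quotient. Then $V$ comes from a twist of a Hilbert modular form.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[\S5]{NT}}]\label{nt}
Let $g$ be a Hilbert newform of weights $\geq2$ over $F$ which does not have complex multiplication by a subfield of $F(\mu_{p^\infty})$. Then $H^1_f(F,\ad^0V_g)=0$.
\end{thm}

\begin{thm}[\cite{Soule}]\label{soule}
If $\psi$ is a character of $G$ of finite order and $n\geq2$, then $H^2(G,\Eb(\psi\cyc^n))=0$.
\end{thm}

\begin{lem}\label{finite}
The ring $R_0$ is finite over $\OO$.
\end{lem}

\begin{proof}
Let $v\mid p$, and consider the Fontaine--Laffaille module of $\rho|_{G_v}$ over an Artinian quotient of $R$. Modulo the maximal ideal, its Frobenius is bijective on $\mathbb D(\chi_1)$ and zero on $\mathbb D(\chi_2)$. By Fitting's lemma it has a subobject of rank one, complementary to $\Fil^{k-1}$. Hence $\rho|_{G_v}$ is an extension of $\delta\psi_v^{-1}$ by an unramified character $\psi_v$ lifting $\chi_1$. As $\chi_1\neq\chi_2$ on $G_v$, Hensel's lemma shows that $\psi_v$ takes values in the ring of traces $R_0$.

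After a twist by the Teichm\"uller lift of $\chi_1^{-1}$, the trace of $\rho$ gives a surjection $R^{\mathrm{ps,ord}}\to R_0$. It maps the Iwasawa algebra to $\OO$, because the $\psi_v$ are unramified. Now apply Theorem \ref{pan}(1).
\end{proof}

The next lemma shows that $\bR$, unlike its completion $R$, also sees lattices with non-split reduction.

\begin{lem}\label{points}
Let $S$ be a finite local $\OO$-algebra. The map $\xi\mapsto\xi\circ\rho$ is a bijection from the $\OO$-algebra homomorphisms $\bR\to S$ to the adapted representations over $S$.
\end{lem}

\begin{proof}
The submodules $R_0\oplus R_{-1}$ and $R_1\oplus R_0$ of $R^2$ are $G$-stable, finite over $\OO$ and Fontaine--Laffaille. For any $\xi$, the representation $\xi\circ\rho$ is a quotient of their direct sum tensored with $S$. So it is adapted. It determines $\xi$, because the entries of $\rho$ generate $\bR$.

Conversely, let $\rho'$ be adapted. By passing to the limit we may assume that $S$ is Artinian. Let $S'\subset S[u^{\pm1}]$ be the graded $\OO$-algebra generated by the entries of the conjugate of $\rho'$ by $\diag(u,1)$. By \eqref{entries}, the ring $S'_0$ is local with residue field $\F$, and $\mathfrak n=\m_{S'_0}\oplus\bigoplus_{n\neq0}S'_n$ is an ideal. Over $S'/\mathfrak n^j$ the conjugated representation lifts $\rb$, so we get compatible graded maps $R\to S'/\mathfrak n^j$. Each $S'_n$ is finite, so it injects into $S'/\mathfrak n^j$ for large $j$, by Krull's theorem. We obtain a map $\bR\to S'$, and it remains to put $u=1$.
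\end{proof}

\begin{pro}\label{RT}
The traces of the $V_g$, for $g\in\mathcal N$, induce an isomorphism $R^c\simeq T$.
\end{pro}

\begin{proof}
The algebra $R_0\otimes\Eb$ is a product of Artinian local rings, one for each homomorphism $\mathfrak x:R_0\to\Eb$. We call $\mathfrak x$ \emph{reducible} if it kills $R_1R_{-1}$, and \emph{irreducible} otherwise.

Let $\mathfrak x$ be reducible. Then $\psi_i=\mathfrak x\circ\rho_{ii}$ is a character, and $\psi_2/\psi_1=\psi\cyc^{1-k}$ with $\psi$ of finite order. A linear form $\mu$ on $R_{-1}\otimes_{\mathfrak x}\Eb$ gives a representation
$$
\begin{pmatrix}\psi_1&0\\ \mu\circ\rho_{21}&\psi_2\end{pmatrix}.
$$
If $\mu\neq0$, it is a quotient of $(R_0\oplus R_{-1})\otimes\Eb$, hence crystalline above $p$. Since $k\geq2$, we have $H^1_f(F_v,\psi\cyc^{1-k})=0$ for $v\mid p$ and $H^1(F_v,\psi\cyc^{1-k})=0$ for $v\in\Sigma$. So the class of the extension is locally trivial everywhere. By Poitou--Tate duality, the space of such classes is dual to a subspace of $H^2(G,\psi^{-1}\cyc^k)$, which vanishes by Theorem \ref{soule}. The extension is therefore split. The splitting is stable under $\sigma$, which forces $\mu\circ\rho_{21}=0$, and so $\mu=0$. Thus $R_{-1}$, and with it $R_{-r}$, vanishes at $\mathfrak x$.

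Let $\mathfrak x$ be irreducible. Choose $\beta\in R_1$ and $\beta'\in R_{-1}$ with $\mathfrak x(\beta\beta')\neq0$. After inverting $\beta\beta'$, the ring $\bR$ is a ring of Laurent polynomials in $\beta'$ over its part of weight zero. So $R_{-r}$ is free of rank one at $\mathfrak x$, and $\mathfrak x$ extends to $\bR$. The resulting representation is crystalline and ordinary above $p$. It is irreducible, because neither eigenline of $\sigma$ is stable. By Theorem \ref{pan}(2) and local-global compatibility, it is $V_g$ for some $g\in\mathcal N$. Conversely, each $g\in\mathcal N$ gives an irreducible point, by Lemma \ref{points}.

A tangent vector $R_0\to\Eb[\epsilon]$ at such a point extends to $\bR$ in the same way. It gives a class in $H^1(G,\ad^0V_g)$ which is crystalline above $p$. For $v\in\Sigma$ we have $H^1(F_v,\ad^0V_g)=H^1_f(F_v,\ad^0V_g)$, because the local component of $g$ is generic. Moreover $V_g$ is crystalline, so it is not induced from a quadratic extension ramified above $p$. Theorem \ref{nt} thus applies, and the class vanishes. As $R_0$ is generated by traces, the tangent vector is zero.

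We have shown that $R^c\otimes\Eb=\prod_{g\in\mathcal N}\Eb$. By Propositions \ref{duality}(1) and \ref{presentation} and Lemma \ref{finite}, the ring $R^c$ is torsion free. It is generated by the traces of Frobenius elements, so it equals $T$.
\end{proof}

\subsection{The length of the Selmer group}

\begin{thm}\label{main1}
We have $\len_{\OO}H^1_\Sigma(F,W_f)=\len_{\OO}\OO/\eta_f^\Sigma$.
\end{thm}

\begin{proof}
By Lemma \ref{points}, an adapted basis of $\cM_f$ gives a homomorphism $\xi:\bR\to\OO$. Some lower left entry is a unit, so $\xi(R_{-1})=\OO$. By Propositions \ref{duality}(2) and \ref{RT}, the conormal module $\Phi$ has the same length as $\OO/\eta_f^\Sigma$.

Let $I=\lambda^{-n}/\OO$, and let $\OO\oplus I$ be the trivial square-zero extension. Then $\Hom_\OO(\Phi,I)$ is the set of points of $X(\OO\oplus I)$ which lift the section. Equivalently, it is the set of lifts $\bR\to\OO\oplus I$ of $\xi$, modulo the action of $1+I$ through the grading. By Lemma \ref{points}, such lifts are the cocycles of $G$ in $W_f[\lambda^n]$ which vanish at $\sigma$ and are Fontaine--Laffaille above $p$. The group $1+I$ acts by adding the coboundaries of diagonal matrices, that is, of $\sigma$-invariant elements. Since $\sigma$ has order prime to $p$, the quotient is the group of Fontaine--Laffaille classes in $H^1(G,W_f[\lambda^n])$. In the limit over $n$ we get
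$$
\Hom_\OO(\Phi,E/\OO)\simeq H^1_\Sigma(F,W_f),
$$
and the theorem follows.
\end{proof}

\section{Integral cohomology of modular curves}

From now on $F=\Q$, so that $r=1$. For $\ell\in\Sigma$, let $s_\ell$ be the Swan conductor of $\rb$ at $\ell$, and put
$$
M=\prod_{\ell\in\Sigma}\ell^{2+s_\ell}.
$$
We take $\Sigma$ large enough that $M\geq5$. We fix a number field $K\subset\C$ containing the coefficients of $f$ and the $M$-th roots of unity, and we take $E=K_\lambda$. We write $M_k(\OO)$ and $S_k(\OO)$ for the modules of modular forms and of cusp forms of weight $k$ on $\Gamma_1(M)$ with $q$-expansion over $\OO$.

\subsection{Hecke algebras}
It is convenient to let the character vary. Let $\Delta$ be the maximal $p$-quotient of $(\Z/M\Z)^\times$. It is the Galois group of the maximal abelian $p$-extension of $\Q$ unramified outside $\Sigma$. Put
$$
\bR'=\bR\otimes\OO[\Delta],\qquad T'=T\otimes\OO[\Delta],
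$$
and let $\rho'$ be the twist of $\rho$ by the tautological character of $\Delta$. By Propositions \ref{duality} and \ref{RT},
\begin{equation}\label{dualizing}
R'_{-1}\simeq\Hom_\OO(T',\OO).
\end{equation}
The congruence ideal of $f$ in $T'$ is $\eta'=\varphi(M)\eta_f^\Sigma$, where $\varphi$ is Euler's function.

Since $p$ is odd, the $\Eb$-points of $R'_0$ are determined by the trace of $\rho'$. The irreducible ones are the points of $T'$. They correspond to all newforms $g$ of weight $k$, level supported in $\Sigma$ and residual representation $\rb$. The ring $R'_0/R'_1R'_{-1}$ classifies the diagonal Fontaine--Laffaille lifts of $\rb$, so
\begin{equation}\label{reducible}
R'_0/R'_1R'_{-1}\simeq\OO[\Delta\times\Delta].
\end{equation}
Each of its points is a representation $V_g=\psi_1\oplus\psi_2\cyc^{1-k}$ with $\psi_1,\psi_2$ of finite order. Here $g$ denotes the normalized primitive Eisenstein series attached to $(\psi_1,\psi_2)$.

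For $g$ of either kind, put $g^\Sigma=\sum_{(n,M)=1}a_n(g)q^n$. As $\Sigma\neq\emptyset$, this is a modular form even when $g$ is the series $E_2$ of level one. Let $\m$ be the maximal ideal attached to $f^\Sigma$ in the $\OO$-algebra generated by the diamond operators and the $T_n$ with $p\nmid n$. Let $\TT$ be the image of this algebra in $\End M_k(\OO)_\m$.

\begin{lem}\label{hecke}
The forms $g^\Sigma$ attached to the points of $R'_0$ are a basis of $M_k(\OO)_\m\otimes\Eb$. The algebra $\TT$ is the image of $R'_0$ in $\prod_g\Eb$, and its cuspidal quotient is $T'$. The pairing $(t,h)\mapsto a_1(th)$ gives isomorphisms
$$
M_k(\OO)_\m\simeq\Hom_\OO(\TT,\OO),\qquad S_k(\OO)_\m\simeq\Hom_\OO(T',\OO).
$$
\end{lem}

\begin{proof}
The exponent of $\ell$ in the level of $g$ is $2+s_\ell-\dim V_g^{I_\ell}$. On the span of the $g(\ell^i\tau)$ with $0\leq i\leq\dim V_g^{I_\ell}$, the operator $U_\ell$ has characteristic polynomial $Y\det(Y-\Frob_\ell\mid V_g^{I_\ell})$. Its non-zero roots are $p$-adic units, and $U_\ell\in\m$. So the forms of level $M$ obtained from $g$ contribute exactly the line of $g^\Sigma$. In particular $U_\ell=0$ in $\TT$, and $\TT$ is generated by traces and determinants of Frobenius elements. This proves the first two assertions.

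Let $\alpha\in R_0'$ be the value at $\Frob_p$ of the unramified subcharacter of $\rho'|_{G_p}$. Then $T_p=\alpha+\langle p\rangle p^{k-1}\alpha^{-1}$ lies in $\TT$, so $\TT$ contains all the $T_n$. The constant terms of the $g^\Sigma$ vanish. The last assertion now follows from $a_1(T_nh)=a_n(h)$.
\end{proof}

\subsection{The lattice given by cohomology with compact support}
Let $\mathcal V$ be the $(k-2)$-nd symmetric power of the first cohomology, with coefficients in $\OO$, of the universal elliptic curve over $Y_1(M)$. Put
$$
H=H^1_c(Y_1(M)_{\overline\Q},\mathcal V)_\m .
$$
By the theory of Eichler--Shimura and Deligne, $H$ is a $\TT[G]$-module, free over $\OO$. The space $H\otimes\Eb$ is the sum of one copy of $V_g$ for each cusp form $g^\Sigma$ and of one line for each Eisenstein series $g^\Sigma$.

Since $p>k$ and $p\nmid M$, the comparison theorem of Faltings applies (\cite[\S1]{FJ}, see also \cite[\S1.2]{DFG}). It states that $H$ is Fontaine--Laffaille and that $\mathbb D(H)$ is the $\m$-part of integral de Rham cohomology with compact support. The filtration has jumps $0$ and $k-1$, and $\Fil^{k-1}$ is the module of cusp forms. The quotient $\gr^0$ is dual to the module of all modular forms, by Serre duality.

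We twist Serre duality by the automorphism $wh(\tau)=M^{-1}\tau^{-k}h(-1/M\tau)$ of $M_k(\OO)$. This gives a perfect pairing $\langle\ ,\ \rangle$ for which the Hecke operators are self-adjoint. By Lemma \ref{hecke} we obtain
\begin{equation}\label{hodge}
\Fil^{k-1}\mathbb D(H)=\Hom_\OO(T',\OO),\qquad \gr^0\mathbb D(H)=\TT\cdot\nu,
\end{equation}
where $\nu$ is the free generator defined by $\langle\nu,h\rangle=a_1(h)$.

Write $H=H_1\oplus H_2$, where $\sigma$ acts on $H_1$ trivially and on $H_2$ by $\delta(\sigma)$.

\begin{lem}\label{pieces}
As $\TT$-modules, $H_1\simeq\TT$ and $H_2\simeq\Hom_\OO(T',\OO)$.
\end{lem}

\begin{proof}
Each $V_g$ is ordinary at $p$. By \eqref{hodge}, the Eisenstein lines have the single jump $0$, so they are unramified at $p$. Hence $H_1=H^{I_p}$ is $G_p$-stable, $\mathbb D(H_1)$ has the single jump $0$, and $\mathbb D(H/H_1)$ has the single jump $k-1$. By strictness, $\mathbb D(H_1)\simeq\gr^0\mathbb D(H)$ and $\mathbb D(H/H_1)\simeq\Fil^{k-1}\mathbb D(H)$.

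A Tate twist of an unramified module becomes functorially isomorphic to its Fontaine--Laffaille module after tensoring over $\Z_p$ with the Witt vectors of $\overline\F_p$. Finite $\TT$-modules which become isomorphic after this faithfully flat extension are isomorphic. So the lemma follows from \eqref{hodge}.
\end{proof}

\begin{pro}\label{generation}
The $\TT[G]$-module $H$ is generated by $H_1$. In particular, the image of $H$ in the factor $V_f$ of $H\otimes E$ is $\cM_f$, up to homothety.
\end{pro}

\begin{proof}
Let $e_1,e_2$ be the projectors onto $H_1,H_2$; they are polynomials in $\sigma$. Let $\Theta$ be the image of $\TT[G]$ in $\End H$, and let $\Theta_{ij}=e_i\Theta e_j$. For $i\neq j$, the operator $e_i\gamma e_j$ kills the Eisenstein lines. On each $V_g$, in a basis of eigenvectors of $\sigma$, it is given by the image of $\rho'_{ij}(\gamma)$ under a homomorphism $\bR'\to\Eb$. This has two consequences.

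First, $\rho'_{21}(\gamma)\mapsto e_2\gamma e_1$ defines an $R_0'$-linear surjection $R'_{-1}\to\Theta_{21}$. Compose it with evaluation at a generator of $H_1$. We get a $T'$-linear map $R'_{-1}\to H_2$ with image $\Theta_{21}H_1$. By \eqref{dualizing} and Lemma \ref{pieces}, its source and its target are both isomorphic to $\Hom_\OO(T',\OO)$, whose endomorphism ring is $T'$. Hence
$$
\Theta_{21}H_1=zH_2\quad\text{for some }z\in T'.
$$

Second, $\Theta_{12}\Theta_{21}$ acts on $H_1$ as the image $\mathfrak I$ of $R'_1R'_{-1}$ in $\TT$. The ring \eqref{reducible} is reduced and torsion free. So $\mathfrak I$ consists of all the elements of $\TT$ which vanish on the Eisenstein series.

Now let $H'=\Theta_{12}H_2\subset H_1$. It is a $T'$-module, and it is non-zero because $V_f$ is irreducible. Its Eisenstein components vanish and $H_1\simeq\TT$, so
$$
H'\subset\mathfrak IH_1=\Theta_{12}\Theta_{21}H_1=zH'.
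$$
By Nakayama's lemma $z$ is a unit, and $\Theta_{21}H_1=H_2$. The last assertion follows from the description of $\cM_f$ in Section \ref{sec:selmer}.
\end{proof}

\section{Periods and adjoint $L$-values}

\subsection{Definition of the period}
We realize the motive of $f$, over $K$, as the quotient of the compactly supported cohomology of $Y_1(M)$ cut out by the eigenvalues of $f^\Sigma$. The images of integral cohomology are lattices over $\OO_{(\lambda)}=K\cap\OO$ in its Betti and de Rham realizations. By Proposition \ref{generation} and the exactness of $\mathbb D$, their completions are $\cM_f$ and $\mathbb D(\cM_f)$. Let $F_\infty$ be the $\C$-linear involution of the Betti realization induced by complex conjugation.

\begin{defn}
Let $\omega_1$ generate $\Fil^{k-1}$, and let $\omega_0$ generate $\gr^0$, in the de Rham lattice. The period $\Omega_f\in\C^\times/\OO_{(\lambda)}^\times$ is defined by
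$$
F_\infty\omega_1\equiv\Omega_f\,\omega_0\pmod{\Fil^{k-1}}.
$$
\end{defn}

Let $\mathcal A\subset A_f$ be the integral structure formed by the trace zero endomorphisms of these lattices, and let $\mathcal B=\mathcal A(1)$. The plus part of the Betti lattice of $\mathcal A$ is generated by $F_\infty$. The tangent space of $\mathcal A$ is generated by the map $\omega_1\mapsto\omega_0$. So $\Omega_f$ is Deligne's period $c^+(\mathcal A)$. Since $\mathcal A$ is self-dual with trivial determinant, and its minus part has rank two, we have
\begin{equation}\label{deligne}
c^+(\mathcal B)=(2\pi i)^2\,\Omega_f .
\end{equation}

\subsection{The congruence ideal as an $L$-value}
For $x,y\in\C^\times$, we write $x\sim y$ if $x/y\in\OO_{(\lambda)}^\times$. A superscript $\Sigma$ on an $L$-function means that the Euler factors at $\Sigma$ are omitted. The Petersson norm is computed below as in \cite{Hida}.

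\begin{thm}\label{main2}
The number $L^\Sigma(1,\Ad f)/\big((2\pi i)^2\Omega_f\big)$ lies in $K$ and generates $\eta_f^\Sigma$.
\end{thm}

\begin{proof}
We use the symbols $\eta_f^\Sigma$ and $\eta'$ also for generators in $K$ of these ideals. The class of a cusp form $h$ is $\omega_h=(2\pi i)^{k-1}h(\tau)\,dz^{k-2}d\tau$.

By strictness and \eqref{hodge}, $\Fil^{k-1}\mathbb D(\cM_f)$ is the projection of $\Hom_\OO(T',\OO)$ to the line of $f^\Sigma$. The idempotent of $f$ in $T'\otimes E$ has exact denominator $\eta'$. So we may take $\omega_1=\eta'^{-1}\omega_{f^\Sigma}$. For $\omega_0$ we may take the image of $\nu$, so that $\langle\omega_0,f^\Sigma\rangle=1$. Therefore
\begin{equation}\label{step1}
\eta'\,\Omega_f\sim\langle F_\infty\omega_{f^\Sigma},f^\Sigma\rangle .
\end{equation}

Put $h^*(\tau)=\overline{h(-\overline\tau)}$. Let $(h_1,h_2)$ be the integral of $h_1\overline{h_2}\,y^{k-2}dx\,dy$ over $Y_1(M)(\C)$. We have $F_\infty\omega_h=\pm\overline{\omega_{h^*}}$. The de Rham pairing is $(2\pi i)^{1-k}$ times the integral of the wedge product, where $dz^{k-2}$ and $d\overline z^{\,k-2}$ pair to $\pm(2iy)^{k-2}$. Hence
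\begin{equation}\label{step2}
\langle F_\infty\omega_{f^\Sigma},f^\Sigma\rangle\sim(4\pi)^{k-1}\big(wf^\Sigma,(f^\Sigma)^*\big).
\end{equation}

Write $f^\Sigma=\sum_{d\mid M/N}c_d\,f(d\tau)$. The coefficient $c_{M/N}=\pm\prod_{\ell\in\Sigma}\det(\Frob_\ell\mid V_f^{I_\ell})$ is a unit at $\lambda$. The operator $w$ sends $f(d\tau)$ to a multiple of $f^*(M\tau/Nd)$. The factor is a unit, because $w$ is an automorphism of $M_k(\OO)$. It follows that $u=a_1(wf^\Sigma)$ is a unit, and that $a_n(wf^\Sigma)=u\,\overline{a_n(f)}$ for $(n,M)=1$.

Rankin's formula now gives
$$
\big(wf^\Sigma,(f^\Sigma)^*\big)=u\,\frac{(k-1)!}{(4\pi)^k}\,\mathrm{vol}(Y_1(M))\,\operatorname*{Res}_{s=1}\sum_{(n,M)=1}\frac{|a_n(f)|^2}{n^{s+k-1}}.
$$
The Dirichlet series equals $\zeta^\Sigma(s)L^\Sigma(s,\Ad f)/\zeta^\Sigma(2s)$. The volume is $M^2\zeta^\Sigma(2)/\pi$, and the residue of $\zeta^\Sigma$ is $\varphi(M)/M$. Thus
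\begin{equation}\label{step3}
(4\pi)^{k-1}\big(wf^\Sigma,(f^\Sigma)^*\big)=u\,(k-1)!\,M\varphi(M)\,\frac{L^\Sigma(1,\Ad f)}{4\pi^2}.
\end{equation}
Since $\eta'\sim\varphi(M)\eta_f^\Sigma$, the theorem follows from \eqref{step1}, \eqref{step2} and \eqref{step3}.
\end{proof}

\section{The Tamagawa number conjecture}\label{sec:TNC}

We use the formulation of Fontaine and Perrin-Riou \cite{FP}, as in \cite[\S2.4]{DFG}. Its $\lambda$-part does not depend on the choice of a lattice, and it is insensitive to enlarging $K$. We need two facts which do not involve the global residual representation.

\begin{enumerate}
\item[(a)] If $\lambda\nmid Nk!$, the local Tamagawa ideals $\Tam^0_p(\mathcal A)$ and $\Tam^0_p(\mathcal B)$, taken with respect to the Fontaine--Laffaille lattices, are trivial \cite[\S2.4]{DFG}. For $\mathcal A$ this is the description of $H^1_f$ by extensions of Fontaine--Laffaille modules. For $\mathcal B$ it then follows from the conjecture $C_{EP}$, which is proved for crystalline representations in \cite{BB}; the Gamma factors are units because $p>k$.
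\item[(b)] The conjectures for $A_f$ and $A_f(1)$ are equivalent \cite[\S2.4]{DFG}. This uses the functional equation, the statement (a), and duality for the Tate--Shafarevich groups and the Tamagawa ideals away from $p$. The two global $H^0$ terms enter both conjectures in the same way.
\end{enumerate}

\begin{thm}\label{main3}
Let $f$ be an elliptic newform of weight $k\geq2$ and level $N$, and let $\lambda\nmid Nk!$ be an Eisenstein prime of $f$. Then the $\lambda$-part of the Tamagawa number conjecture holds for $A_f$ and $A_f(1)$.
\end{thm}

\begin{proof}
By (b), it suffices to treat $A_f(1)$. Choose $\Sigma$ as in the last two sections. Let $C_\Sigma$ be the Selmer complex of $\mathcal B_\lambda=\Hom(W_f,(E/\OO)(1))$ with the Bloch--Kato condition at $p$ and the zero condition at $\Sigma$. Omitting the Euler factor at $\ell\neq p$ corresponds to replacing the local condition at $\ell$ by zero. As $A_f(1)$ is critical and $p$ is odd, the conjecture therefore asserts that $C_\Sigma$ has finite cohomology and that
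\begin{equation}\label{TNC}
\ord_\lambda\frac{L^\Sigma(1,\Ad f)}{c^+(\mathcal B)}=\ord_\lambda\Tam^0_p(\mathcal B)+\sum_i(-1)^i\len_\OO H^i(C_\Sigma).
\end{equation}

Clearly $H^0(C_\Sigma)=0$. By Poitou--Tate duality, $H^2(C_\Sigma)$ is dual to $H^1_\Sigma(\Q,W_f)$, which is finite by Theorem \ref{main1}. Likewise $H^3(C_\Sigma)$ is dual to $H^0(\Q,W_f)$. This group vanishes, because the reduction of $\cM_f$ is a non-split extension of distinct characters. The Euler characteristic of $C_\Sigma\otimes E$ is zero by criticality, so $H^1(C_\Sigma)$ is finite. Hence it equals $H^0(C_\Sigma\otimes^{\mathbb L} E/\OO)$. The latter group is zero, because global invariants inject into local invariants at any $\ell\in\Sigma$.

By (a), the right side of \eqref{TNC} is thus the length of $H^1_\Sigma(\Q,W_f)$. By Theorem \ref{main1} this is $\ord_\lambda\eta_f^\Sigma$. By \eqref{deligne} and Theorem \ref{main2}, so is the left side.
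\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorems \ref{thm:DFG} and \ref{main3}, the only remaining case with $\lambda\nmid Nk!$ is that of an irreducible residual representation induced from the quadratic subfield of $\Q(\mu_p)$. Its image has order prime to $p$, so the projective image of $I_p$ is cyclic. As $p$ ramifies in the quadratic field, this cyclic group has order $2$. By Fontaine--Laffaille theory its order is $(p\mp1)/\gcd(k-1,p\mp1)$, for one choice of sign. Since $k-1\leq p-2$, this forces $2(k-1)=p\mp1$, that is, $p=2k-1$ or $p=2k-3$. The assertion on elliptic curves is the case $k=2$, by the modularity theorem.
\end{proof}

\end{document}
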